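\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{RHP}{Riemann-Hilbert Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\bp}{\begin{pmatrix}}
\newcommand{\ep}{\end{pmatrix}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Asymptotic classification for the tt*-Toda equations]{Complete asymptotic classification and connection formulae for the real meromorphic solutions of the tt*-Toda equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the behavior at zero and at infinity of every real meromorphic radial solution of the 2D periodic Toda equation of type $A_n$, for all $n$ and both signs. This includes the tt*-Toda equation, and no genericity assumption is made. The solutions fall into finitely many classes, indexed by compositions of $n+1$, which run from the generic solutions through a hierarchy of separatrices to the decaying ones. At infinity each class is described by the theta function of one hyperelliptic curve. The class and the phases are obtained from the behavior at zero by a Euclidean algorithm.
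\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $n\ge1$ and $N=n+1$. The radial solutions of the 2D periodic Toda equation of type $A_n$ satisfy
\begin{equation}\label{toda}
w_j''+\frac1x w_j'=2\epsilon\big(e^{2(w_{j+1}-w_j)}-e^{2(w_j-w_{j-1})}\big),\qquad w_{j+N}=w_j,\quad \epsilon=\pm1 .
\end{equation}
For $\epsilon=1$ they give primitive harmonic maps into a flag manifold. For $\epsilon=-1$, \eqref{toda} is the tt*-Toda equation of Cecotti and Vafa \cite{CV}. After subtracting a common multiple of $\ln x$ we assume that $w_0+\dots+w_n$ is constant. The anti-symmetry $w_j+w_{n-j}=0$ is allowed but not required.

Equation \eqref{toda} is isomonodromic \cite{GIL}, so the functions $u_j=e^{2w_j}$ continue meromorphically along $x>0$ \cite{Miwa}. We call a solution \emph{real} if all $u_j$ are real there. This covers every solution for which the $w_j$ are real on some interval, and also the ``partner'' equations of \cite{GIKMO2}, where some $u_j$ are negative.

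For $n=1$, and for $n=2$ with anti-symmetry, \eqref{toda} reduces to a third Painlev\'e equation. Its asymptotics and connection formulae are treated in \cite{MTW,Kit,KV,FIKN,Shi,GIKMO1,GIKMO2,IMY}. For general $n$, connection formulae were proved for solutions of the tt*-Toda equation that decay at infinity, in particular for the global ones \cite{TW,Moc,GIL}. Guest, Its, Kosmakov, Miyahara and Odoi \cite{GIKMO1} posed the problem of finding them for the general solution with $\epsilon=-1$ and arbitrary $n$. Here we solve this problem for all real solutions.

For $n=1$ there is a dichotomy: a real solution of the tt*-Toda equation either decays or has singular trigonometric asymptotics \cite{IMY}. In higher rank there are many intermediate regimes. They are labelled as follows. A \emph{type} is an ordered decomposition $N=N_1+N_2+\cdots$ into positive integers such that
\begin{itemize}
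\item if $\epsilon^N=-1$, every part is odd;
\item if $\epsilon^N=1$, every part is even or equal to $1$.
\end{itemize}
In the second case a maximal run of $r$ ones is called a \emph{band} of weight $r$, and it has $r-1$ \emph{nodes}. Every other part, in either case, is called a \emph{wall}, of weight equal to that part. Let $g+1$ be the number of walls and bands, and $s$ the number of nodes.

Put $Z=e^{i\pi\lambda/N}$. By a trigonometric polynomial of degree at most $d$ we mean a linear combination of $Z^{-d},Z^{2-d},\dots,Z^d$. In section \ref{direct} we attach to each solution a quotient
\[
R(\lambda)=f(\lambda)/W(\lambda),\qquad W=Z^{-N}+\dots+Z^N,\qquad R(\lambda+N)=\epsilon^NR(\lambda),
\]
of coprime trigonometric polynomials. We list its poles $\sigma_j$, $j\in\Z$, with multiplicity, so that $\Re\sigma_j\le\Re\sigma_{j+1}$, $\sigma_{j+N}=\sigma_j+N$ and $\sum_{j=0}^n(\sigma_j-j-\frac12)=0$. Let
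\[
\pi_m(\lambda)=(2\pi)^{N/2}N^{m-\lambda}\prod_{l=1}^N\Gamma\Big(\frac{\lambda-\sigma_{m-l}}N\Big)^{-1}.
\]

\begin{thm}\label{main}
Let $n\ge1$, $\epsilon=\pm1$, and consider any real solution of \eqref{toda}.

\textup{(i)} Suppose $\Re\sigma_{m-1}<\Re\sigma_m$. Let $\mu_i(x)$ be the sum of the residues of $\lambda^ix^{2\lambda}R(\lambda)\pi_m(\lambda)^2$ at the distinct points among $\sigma_m,\dots,\sigma_{m+n}$. There is $\delta_0>0$ such that, for $1\le l\le N$ and $x\to0$,
\begin{equation}\label{zero}
\prod_{j=m}^{m+l-1}\epsilon^jx^{2j+1}u_j=\det(\mu_{i+i'})_{0\le i,i'<l}+O\big(x^{2\Re(\sigma_m+\dots+\sigma_{m+l-1})+\delta_0}\big).
\end{equation}
In particular the behavior at zero determines the principal parts of $R$.

\textup{(ii)} The algorithm of Proposition \ref{euclid}, applied to $(f,W)$, produces a type. For every $j$ and every $\delta>0$,
\begin{equation}\label{infty}
\epsilon^ju_j(x)=i\,b^{2j+1}e^{-2S(\infty)-2xU_0}\,\frac{\Theta_{j+1}(x)}{\Theta_j(x)}+O\Big(\frac1x\Big),\qquad x\to\infty,
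\end{equation}
uniformly on the set $|\Theta_j|\ge\delta\|\Theta_j\|$. Here
\begin{equation}\label{Theta}
\Theta_j=\sum_{\mathbf m\in\Z^g\times\{-1,0,1\}^s}\ \prod_\alpha c_\alpha(m_\alpha)\Big(\frac{e^{xU(e_\alpha)}}{B(e_\alpha)^j}\Big)^{2m_\alpha}\prod_{\alpha<\beta}E_\alpha(e_\beta)^{2m_\alpha m_\beta},
\end{equation}
and $\|\Theta_j\|$ is the sum of the absolute values of the terms. The quantities $b,U_0,e_\alpha,U,B,E_\alpha$ depend only on the type. They are defined in section \ref{conn} on a hyperelliptic curve of genus $g$. The \emph{connection formulae}, which express $S(\infty)$ and the $c_\alpha$ through $R$, are \eqref{kappa}, \eqref{S} and \eqref{c}.

\textup{(iii)} The excluded set is small: the upper limit, as $x_0\to\infty$, of its measure in $[x_0,x_0+1]$ tends to $0$ with $\delta$. Outside it, the rescaled spectral curve of the solution converges to a curve $z+\epsilon^N/z=P(y)$ of geometric genus $g$ which depends only on the type. Different types give different $P$, and every type occurs.
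\end{thm}

If the $\Re\sigma_j$ are distinct, (i) says that $w_j=\gamma_j\ln x+\rho_j+o(1)$, where $\sigma_j=j+\frac12+\gamma_j$ and
\begin{equation}\label{Rexp}
R=\frac\pi N\sum_{j=0}^n\varrho_j\cot\frac{\pi(\lambda-\sigma_j)}N,\qquad
\varrho_j=\frac{\epsilon^je^{2\rho_j}N^{2\gamma_j+1}}{(2\pi)^N}\prod_{l=1}^{n}\Gamma\Big(\frac{\sigma_j-\sigma_{j-l}}N\Big)^2 .
\end{equation}
This holds up to an irrelevant additive constant if $\epsilon^N=1$, and with $1/\sin$ in place of $\cot$ if $\epsilon^N=-1$. Formula \eqref{zero} also covers logarithmic behavior and singularities accumulating at $0$.

The generic type is $(1,\dots,1)$, and the decaying solutions of the tt*-Toda equation have type $(N)$. For $\epsilon=-1$ and odd $N$ the number of regimes is the Fibonacci number $F_N$. For $N=4$ there are six:
\[
\begin{array}{c|cccccc}
\text{type}&(1,1,1,1)&(1,1,2)&(2,1,1)&(1,2,1)&(2,2)&(4)\\ \hline
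(g,s)&(0,3)&(1,1)&(1,1)&(2,0)&(1,0)&(0,0)
\end{array}
\]
The proof gives (i) for all complex solutions, and (ii) for all complex solutions that admit the factorization \eqref{fact}. Generic complex monodromy data do. For the latter, with $\epsilon^N=1$, a large-$x$ expansion was proposed by Gavrylenko, Grassi and Hao \cite{GGH} on the basis of a formal analytic continuation. We do not treat the remaining complex solutions at infinity, and we do not compute exponentially small corrections to \eqref{infty}.

In place of the $N\times N$ system used in \cite{GIKMO1} we work with a Jacobi operator in a constant field. This leads to a $2\times2$ Riemann-Hilbert problem in every rank. Section \ref{direct} defines its monodromy data and factorizes them. Section \ref{inverse} applies the nonlinear steepest descent method \cite{DZ,DKMVZ}, and section \ref{nearzero} treats $x\to0$. The main geometric step, the construction of a Boutroux curve with the right sign pattern for each type, is in Appendix \ref{appA}. Appendix \ref{appB} recovers the formulae of \cite{GIKMO1}.

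Several ingredients come from earlier work. The duality between the $2\times2$ and $N\times N$ Lax matrices of the Toda chain is classical \cite{Skl}. Our solutions $p,q$ below are analogues of those of Pasquier and Gaudin \cite{PG}, and isomonodromy for difference equations is developed in \cite{Bor}. Proposition \ref{euclid} is a relative of the Levinson algorithm with singular minors \cite{DGK}. We parametrize curves by a folded version of the combs of Marchenko and Ostrovskii \cite{MO} (compare \cite{NO}); degenerate Toda curves labelled by decompositions of $N$ also appear in gauge theory \cite{CIV}. Absorbing a non-small part of a local parametrix into a pole follows \cite{BI}, and \eqref{Theta} is modelled on theta functions of nodal curves \cite{Mum}.

\section{Direct Monodromy Problem}\label{direct}

\subsection{Lax Pair}
Let a dot denote $\frac x2\partial_x$, and put
\[
h_j=\epsilon^jx^{2j+1}u_j,\qquad \mathsf a_j=h_j/h_{j-1},\qquad \mathsf b_j=\dot h_j/h_j=j+\tfrac12+xw_j' .
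\]
Then $\mathsf a_{j+N}=\mathsf a_j$, $\mathsf b_{j+N}=\mathsf b_j+N$, and \eqref{toda} reads $\dot{\mathsf b}_j=\mathsf a_{j+1}-\mathsf a_j$. This is the Toda lattice, the compatibility condition of
\begin{equation}\label{lax}
\psi_{j+1}+\mathsf b_j\psi_j+\mathsf a_j\psi_{j-1}=\lambda\psi_j,\qquad \dot\psi_j=\tfrac\lambda2\psi_j-\mathsf a_j\psi_{j-1}.
\end{equation}
We work at points $x$ where all $u_j$ are finite and nonzero. The other points are isolated, and our estimates extend to them by continuity.

\begin{lem}\label{jost}
System \eqref{lax} has solutions $p,q$, entire in $\lambda$ of order at most $1$, with
\begin{align*}
p_j&=\frac{\sqrt{2\pi}\,x^\lambda}{\Gamma(\lambda-j+\frac12)}\Big(1+O\Big(\frac1{\lambda-j}\Big)\Big),\\
q_j&=\frac{\sqrt{2\pi}\,(-1)^{j+1}h_jx^{-\lambda}}{\Gamma(j-\lambda+\frac32)}\Big(1+O\Big(\frac1{j-\lambda}\Big)\Big)
\end{align*}
as $\lambda-j$, respectively $j-\lambda$, tends to infinity in any sector $|\arg|\le\pi-\delta$. Moreover $p_{j+N}(\lambda+N)=x^Np_j(\lambda)$ and $q_{j+N}(\lambda+N)=(-\epsilon x)^Nq_j(\lambda)$.
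\end{lem}

\begin{proof}
Write $p_j$ as the stated main term times $m_j$, and let $\mu=\lambda-j-\frac12$. The recurrence becomes
\[
m_{j+1}=\Big(1-\frac{xw_j'}\mu\Big)m_j-\frac{\mathsf a_j}{\mu(\mu+1)}m_{j-1}.
\]
The sequence $xw_j'$ is periodic with mean zero. Hence the product of the first coefficients over all indices below $j$ converges and is $1+O(1/\mu)$. After dividing by it we get a Volterra equation whose kernel has sum $O(1/\mu)$, and iteration gives $m_j=1+O(1/\mu)$. Any solution that is $O(p_j)$ as $j\to-\infty$ has zero Wronskian with $p$, so it is a multiple of $p$. This gives uniqueness and the shift relation. For $|\lambda|\le r$, running the recurrence from an index near $-2r$ shows that $p_j$ is entire and $O(e^{Cr\ln r})$. The argument for $q$ is the same, with $j\to+\infty$.

The estimates are locally uniform in complex $x$, so they can be differentiated. The difference of the two sides of the second equation in \eqref{lax} solves the first one and is $o(p_j)$, respectively $o(q_j)$. Therefore it vanishes.
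\end{proof}

\subsection{Monodromy Data}
By \eqref{lax}, $W=(p_jq_{j-1}-p_{j-1}q_j)/h_{j-1}$ is independent of $j$ and $x$. Lemma \ref{jost} gives $W(\lambda+N)=(-1)^NW(\lambda)$ and $W\sim2\cos\pi\lambda$ as $\Im\lambda\to\pm\infty$. Thus $W=Z^{-N}+\dots+Z^N$. The product of its roots in $Z^2$ is $(-1)^N$, which makes the numbering of the $\sigma_j$ in the introduction possible.

The sequence $p(\lambda)$ is never zero, and neither is $q(\lambda)$. So at each zero of $W$ we have $q\equiv fp\pmod W$ for a unique invertible jet $f$. It does not depend on $x$, since $p$ and $q$ obey the same evolution, and $f(\lambda+N)=(-\epsilon)^Nf(\lambda)$. By Hermite interpolation we represent $f$ by a trigonometric polynomial of degree at most $N$, coprime to $W$. It is unique if $\epsilon^N=-1$, and unique up to a constant multiple of $W$ otherwise. Put $R=f/W$. Then
\begin{equation}\label{entire}
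q/W-Rp\quad\text{is entire.}
\end{equation}

\subsection{Reality Condition}
For a real solution $p,q,W$ are real on $\R$, and we take $f$ real. Let $\sigma_3=\operatorname{diag}(1,-1)$; it occurs only in exponents. To a wall of weight $d$ we associate one factor
\[
\bp0&1\\-1&A\ep,
\]
where $A$ is a trigonometric polynomial of degree $d$ with both extreme coefficients nonzero. To a band of weight $r$ we associate $r+1$ factors
\[
C_0,\quad Z^{\sigma_3}C_1,\quad\dots,\quad Z^{\sigma_3}C_r,\qquad C_i\in SL_2(\C).
\]
We require nonzero entries in the second row of $C_0$, on the diagonals of $C_1,\dots,C_{r-1}$, and in the second column of $C_r$. The factors $Z^{\sigma_3}C_i$ with $0<i<r$ correspond to the nodes.

\begin{prop}\label{euclid}
For every real solution there are a type and a choice of $f$ such that
\begin{equation}\label{fact}
\bp f\\W\ep=J_1J_2\cdots J_M\bp0\\c_*\ep,\qquad c_*\in\C\setminus\{0\},
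\end{equation}
where $J_1,\dots,J_M$ are factors associated, in order, to the walls and bands of that type.
\end{prop}

\begin{proof}
We lower the degree of a vector $\mathbf v=(v_1,v_2)^T$ of coprime real trigonometric polynomials, starting with $(f,W)^T$. Call $\mathbf v$ reduced if $\deg v_1<\deg v_2$. If $v_1=0$, then $v_2$ is constant and we stop.

\emph{Euclid step.} Let $\mathbf v$ be reduced with $v_1\ne0$, and put $d=\deg v_2-\deg v_1$. Cancelling terms from both ends gives $v_2=Av_1-v_0$, with $A$ real of degree $d$ and $\deg v_0\le\deg v_1$. So $\mathbf v$ is a wall factor times the new vector $(v_0,v_1)^T$.

If $\epsilon^N=-1$, the two components have degrees of opposite parity. Then all the vectors are reduced, each $d$ is odd, and we are done.

Let $\epsilon^N=1$. Then $d$ is even and the constant term of $A$ is free. So a real multiple of the second component of the new vector may be added to the first, as is also the case for the initial vector. Write the vector as $\mathbf v=\mathbf cZ^{-D}+\dots+\bar{\mathbf c}Z^D$; the second entry of $\mathbf c$ is nonzero. If $\mathbf c$ and $\bar{\mathbf c}$ are proportional, use this freedom to make $\mathbf v$ reduced. Otherwise begin a band with the next step.

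\emph{Schur step.} Let $K\in SL_2(\C)$ have columns proportional to $\bar{\mathbf c}$ and $\mathbf c$, in this order. The matrix $KZ^{\sigma_3}K^{-1}$ is real on $\R$. The first entry of $K^{-1}\mathbf v$ contains $Z^D$ but not $Z^{-D}$, and the second contains $Z^{-D}$ but not $Z^D$. Hence $\mathbf v'=KZ^{-\sigma_3}K^{-1}\mathbf v$ is real of degree $D-1$. Its lowest coefficient $\mathbf c'$ satisfies
\begin{equation}\label{nonzero}
(K^{-1}\mathbf c')_2\ne0,\qquad (K^{-1}\bar{\mathbf c}')_1\neq0 .
\end{equation}
Repeat, with matrices $K_1,\dots,K_r$, until the lowest coefficient is proportional to its conjugate. Then choose $K_{r+1}\in SL_2(\R)$ so that $K_{r+1}^{-1}$ times the current vector is reduced. Put $C_0=K_1$ and $C_i=K_i^{-1}K_{i+1}$. By \eqref{nonzero} these are the matrices of a band. It is followed by a Euclid step or by the end of the algorithm.
\end{proof}

For generic complex $(f,W)$ the same steps work, with the highest coefficient in place of $\bar{\mathbf c}$, and give the type $(1,\dots,1)$. From now on only \eqref{fact} is used.

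Call an index $a$ \emph{inner} if $J_a$ and $J_{a+1}$ belong to the same band. Put
\[
\Pi=\bp0&1\\-1&0\ep,\qquad T_a=J_1\cdots J_a,\qquad
\tilde T_a=\begin{cases}T_a\Pi^{-1},&a\text{ inner},\\ T_a,&\text{otherwise}.\end{cases}
\]
The factors $\tilde J_a=\tilde T_{a-1}^{-1}\tilde T_a$ have the same form as the $J_a$, with $Z^{-1}$ in place of $Z$. By induction, $(T_a)_{21}/(T_a)_{22}$ is bounded as $Z\to0$ and tends to $0$ after a wall, and $(T_a)_{22}\sim\prod_{a'\le a}(J_{a'})_{22}$. So we can define nonzero constants by
\begin{equation}\label{kappa}
(T_a)_{22}\sim\kappa_aZ^{-d_a}\quad(Z\to0),\qquad(\tilde T_a)_{22}\sim\tilde\kappa_aZ^{d_a}\quad(Z\to\infty).
\end{equation}
The integers $0=d_0\le\dots\le d_M=N$ depend only on the type. We have $\kappa_0=\tilde\kappa_0=1$ and $\kappa_M=\tilde\kappa_M=1/c_*$. Choose logarithms $\varphi_a=\ln\kappa_a$ and $\tilde\varphi_a=\ln\tilde\kappa_a$ with $\varphi_0=\tilde\varphi_0=0$ and $\varphi_M=\tilde\varphi_M$. For a node, with $J_a=Z^{\sigma_3}C$, put
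\begin{equation}\label{nu}
\nu_a=\frac{\varphi_a+\tilde\varphi_a-\varphi_{a-1}-\tilde\varphi_{a-1}}{2\pi i},\qquad r_a^+=\frac{C_{12}}{C_{22}},\qquad r_a^-=\frac{C_{21}}{C_{11}}.
\end{equation}
Then $e^{2\pi i\nu_a}=C_{11}C_{22}$. We choose the logarithms so that $|\Re\nu_a|\le\frac12$.

\section{Inverse Monodromy Problem and Asymptotics near $x=\infty$}\label{inverse}

\subsection{The Boutroux Curve}
We put $\lambda=xy$ and represent the walls and bands, from right to left, by disjoint cuts $\Sigma_0,\dots,\Sigma_g$ in the $y$-plane, with union $\Sigma$.
\begin{itemize}
\item A wall is an arc, symmetric about $\R$ and oriented upwards. It crosses $\R$ once, at its \emph{foot}. Its upper end is its \emph{tip}.
\item A band is a real segment oriented to the right. Its nodes lie between its two \emph{edges}.
\end{itemize}
The tips, edges and nodes $y_1,\dots,y_M$ correspond, from right to left, to $J_1,\dots,J_M$. The feet, edges and nodes divide $\R$ into intervals $I_0,\dots,I_M$, and $I_a$ lies in a band exactly when $a$ is inner. Let
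\[
\eta_a=\frac{\pi(d_{a-1}+d_a)}{2N}\ \text{ for a tip},\qquad \eta_a=\frac{\pi d_a}N\ \text{ otherwise}.
\]
The subscripts $+$ and $-$ denote boundary values from the left and from the right of an oriented curve.

\begin{prop}\label{curve}
For every type there are such cuts and a function $k$, holomorphic in $\mathcal D=\{\Im y>0\}\setminus\Sigma$, with the following properties.
\begin{enumerate}
\item[(a)] $k=\ln y+O(y^{-2})$ at infinity. On a non-inner $I_a$, $\Im k=\pi d_a/N$. On the bands, $\Re k=0$. On the upper half of the wall with tip $y_a$, $k_++k_-=2i\eta_a$. The function $k-i\eta_a$ vanishes at $y_a$, like a square root at a tip or an edge, and with $ik'(y_a)>0$ at a node.
\item[(b)] The primitive $\Omega=\int y\,dk=y+O(1/y)$ is purely imaginary at every $y_a$.
\item[(c)] Let $G_a=\int_{y_a}^y(k-i\eta_a)\,dy$. If $y_a$ is a tip, then $\Re G_a<0$ on the right side of its wall, from the foot up to but excluding $y_a$.
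\item[(d)] From each $y_a$ two curves $\Gamma_a^\pm$ run to infinity in $\mathcal D$, with $\arg y\to\pi/2$. They are otherwise disjoint and are ordered $\Gamma_1^+,\Gamma_1^-,\Gamma_2^+,\dots$ from right to left. On $\Gamma_a^\pm$ the function $\pm\Re G_a$ is positive and grows linearly at infinity.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{appA}. We extend $k$ and $\Omega$ to the lower half-plane by conjugation and put $G=yk-\Omega$. Then
\begin{equation}\label{Ga}
G=y\ln y-y+O(1/y),\qquad G_a=G-i\eta_ay+\Omega(y_a).
\end{equation}
By (a) and the parity of the weights, $P=e^{Nk}+\epsilon^Ne^{-Nk}$ is a real polynomial of degree $N$. The normalization of the curve $z+\epsilon^N/z=P(y)$ is the genus $g$ surface of $\sqrt{\Delta(y)}$, where $\Delta$ is the monic polynomial whose roots are the ends of the cuts.

\subsection{Theta Function and Connection Formulae}\label{conn}
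Let $e_l$ be the terminal point of $\Sigma_l$. The index $\alpha$ runs over the cuts $l=1,\dots,g$ and the $s$ nodes. For a node $a$ we put $e_\alpha=y_a$. Values at a node are always taken from above. For the next definitions we bend the bands slightly downwards, so that the nodes lie off $\Sigma$.

Consider functions holomorphic in $\overline\C\setminus\Sigma$ whose two boundary values have a constant nonzero product on each cut, equal to $1$ on $\Sigma_0$. Among them,
\begin{itemize}
\item $E_l$ has no zeros, and has winding number $\delta_{ll'}$ around $\Sigma_{l'}$ for $l'\ge1$;
\item $E_a$, for a node $a$, has just one simple zero, at $y_a$, and has winding number $0$ around $\Sigma_1,\dots,\Sigma_g$;
\item $B$ has the same properties as $E_a$, with its zero at $\infty$. We write $B\sim b/y$.
\end{itemize}
These are the exponentials of the normalized abelian integrals of the first and third kinds, based at $e_0$, for the $A$-cycles around $\Sigma_1,\dots,\Sigma_g$. Each is unique up to sign. Riemann's bilinear relations say that the matrix $(\ln|E_l(e_{l'})|)$ is negative definite, and that
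\begin{equation}\label{recip}
E_\alpha(e_\beta)^2=E_\beta(e_\alpha)^2,\qquad E_\alpha(\infty)^2=B(e_\alpha)^2 .
\end{equation}
We fix the signs by $B(e_0)=1$ and $E_\alpha(\infty)=B(e_\alpha)$. Let $U=y+U_0+O(1/y)$ be the normalized integral of the second kind based at $e_0$. It is holomorphic off $\Sigma$, and $U_++U_-=2U(e_l)$ on $\Sigma_l$.

The solution enters through a scalar function, defined with the straight bands. Let $\varphi$ equal $\varphi_a$ on the upper side of $I_a$ and on the sides of the upper half-walls facing $I_a$. Let it equal $\tilde\varphi_a$ on the mirror images of these sides. Put
\begin{equation}\label{S}
S(y)=\frac{\sqrt{\Delta(y)}}{2\pi i}\Bigg(\sum_{l=0}^g\int_{\Sigma_l}\frac{\varphi_++\varphi_-+z_l}{\sqrt{\Delta(t)}_+}\,\frac{dt}{t-y}+\int_{\R\setminus\Sigma}\frac{\varphi_+-\varphi_-}{\sqrt{\Delta(t)}}\,\frac{dt}{t-y}\Bigg).
\end{equation}
Here $z_0=0$, and $z_1,\dots,z_g$ solve the linear system that makes $S(\infty)$ finite. Its matrix is the nonsingular matrix of $A$-periods of the holomorphic differentials. Thus
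\[
S_++S_-=\varphi_++\varphi_-+z_l\ \text{ on }\Sigma_l,\qquad S_+-S_-=\varphi_+-\varphi_-\ \text{ on }\R\setminus\Sigma .
\]
The function $S$ is bounded except at the nodes, where the limit
\[
\chi_a=\kappa_{a-1}^{-1}\lim_{y\to y_a}e^{S(y)}(y-y_a)^{-\nu_a},\qquad 0<\arg(y-y_a)<\pi,
\]
is finite and nonzero. The coefficients in \eqref{Theta}, for a cut $l$ and a node $a$, are
\begin{equation}\label{c}
\begin{gathered}
c_l(m)=E_l(e_l)^{m^2}e^{mz_l},\qquad c_a(0)=1,\\
c_a(\pm1)=E_a'(y_a)\,r_a^\pm\,\frac{\Gamma(1\pm\nu_a)}{\sqrt{2\pi}}\,e^{i\pi(2\nu_a\pm1)/4}\,\chi_a^{\pm2}\,\big(2x|k'(y_a)|\big)^{-\frac12\mp\nu_a}.
\end{gathered}
\end{equation}

For the proof we normalize the dependence on $x$. The differential $dU-d\Omega$ is holomorphic with imaginary $A$-periods. Hence $\Re(U-\Omega)=\sum_l\rho_l\ln|E_l|$ with real $\rho_l$; the constant of integration vanishes, as one sees at $e_0$. Replace $e^{xU}$ everywhere, including in $e^{xU_0}$, by
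\begin{equation}\label{reduce}
e^{xU}\prod_lE_l^{-\lfloor x\rho_l\rfloor}.
\end{equation}
By \eqref{recip}, this shifts the summation index in \eqref{Theta} and multiplies all terms by one factor. The ratio $\Theta_{j+1}/\Theta_j$ is multiplied by $\prod B(e_l)^{-2\lfloor x\rho_l\rfloor}$, and $e^{-2xU_0}$ by the inverse. So the statement of (ii) does not change. We keep the notation $e^{xU}$ for \eqref{reduce}. Now $|e^{xU}|\asymp|e^{x\Omega}|$ uniformly in $y$ and $x$. The parameters
\[
t_l=e^{z_l+2xU(e_l)},\qquad \tau_a^\pm=\pm i\,c_a(\pm1)e^{\pm2xU(y_a)}/E_a'(y_a)
\]
therefore satisfy
\begin{equation}\label{bounds}
|t_l|\asymp1,\qquad\tau_a^\pm=O(1),\qquad\tau_a^+\tau_a^-=O(1/x).
\end{equation}
Also $\|\Theta_j\|\asymp1$, and $\varkappa:=e^{S(\infty)+xU_0}$ satisfies $|\varkappa|\asymp1$.

\subsection{Riemann-Hilbert Problem}
Fix $j$, and put
\[
Y=\bp x^{-j}p_j&x^{-j}q_j/W\\ x^jp_{j-1}/h_{j-1}&x^jq_{j-1}/(h_{j-1}W)\ep .
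\]
By Lemma \ref{jost}, Stirling's formula and \eqref{entire}, $Y$ solves the following problem.

\begin{RHP}\label{RH1}
Find $Y$ such that
\begin{itemize}
\item $\Phi_0=Y\left(\begin{smallmatrix}1&-R\\0&1\end{smallmatrix}\right)$ is entire of order at most $1$;
\item $Y=(I+O(1/y))\,y^{j\sigma_3}e^{-x(y\ln y-y)\sigma_3}$ on the rays $\arg y=\pm\frac\pi4,\pm\frac{3\pi}4$.
\end{itemize}
\end{RHP}

The $(1,2)$ entry of the factor $I+O(1/y)$ is asymptotic to $\epsilon^ju_j/y$. An entire function of order at most $1$ that is bounded on the four rays is constant, by the Phragm\'en-Lindel\"of theorem. So the solution is unique, and it is enough to construct one for large $x$.

\subsubsection{Opening of Lenses}
In the upper half-plane, let region $a$ be the part of $\mathcal D$ adjacent to $I_a$ and lying between $\Gamma_a^-$ and $\Gamma_{a+1}^+$. Let lens $a$ be the part between $\Gamma_a^+$ and $\Gamma_a^-$. For $J=J_a$ we use the factorization
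\[
J=\bp1&J_{12}/J_{22}\\0&1\ep J_{22}^{-\sigma_3}\bp1&0\\J_{21}/J_{22}&1\ep .
\]
Put $\Phi=\Phi_0T_a$ in region $a$. In lens $a$, let $\Phi$ be $\Phi_0T_{a-1}$ times the first of the three factors. In the lens at a tip, $Z$ is exponentially small, so $J_{22}=A$ has no zeros there for large $x$. Put
\[
F=F_a=\kappa_aZ^{-d_a}e^{x(yk-U)-S}\qquad\text{in region $a$ and lens $a+1$}.
\]
In the lower half-plane use the mirror contours, with $\tilde J_a$, $\tilde T_a$ and $\tilde\kappa_aZ^{d_a}$. Define
\[
X=\varkappa^{\sigma_3}\Phi F^{\sigma_3}.
\]

The four rays end in regions $0$ and $M$, and
\[
\Phi_0T_M=Y\bp c_*/W&0\\(T_M)_{21}&W/c_*\ep .
\]
The entries $R$ and $(T_M)_{21}$ grow at most exponentially on these rays, so they are negligible against $e^{\pm2xy\ln y}$. Hence the normalization becomes $X=(I+O(1/y))y^{j\sigma_3}$, and the coefficient of $1/y$ in the $(1,2)$ entry of the first factor is $\varkappa^2\epsilon^ju_j$.

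By Proposition \ref{curve}(a), $F_+=F_-$ on $\R\setminus\Sigma$ and $F_+F_-=1/t_l$ on $\Sigma_l$. So $X$ has no jump on $\R\setminus\Sigma$, and its jump on a band $\Sigma_l$ is $t_l^{\sigma_3}\Pi$. The other jumps in the upper half-plane, with $\Gamma_a^\pm$ oriented towards infinity, are
\[
\begin{gathered}
\bp0&t_l\\-1/t_l&AF_-/F_+\ep\ \text{on a wall},\qquad
\bp1&F_{a-1}^{-2}J_{12}/J_{22}\\0&1\ep\ \text{on }\Gamma_a^+,\\
\Big(\frac{F_a}{F_{a-1}J_{22}}\Big)^{\sigma_3}\bp1&0\\F_a^2J_{21}/J_{22}&1\ep\ \text{on }\Gamma_a^-.
\end{gathered}
\]
Away from the nodes, $|F_a|\asymp|Z^{-d_a}e^{xG}|$. By \eqref{Ga} and the definition of $\eta_a$, the three non-constant matrix entries are
\[
O(e^{2x\Re G_{a,-}}),\qquad O(e^{-2x\Re G_a}),\qquad O(e^{2x\Re G_a}).
\]
The scalar $F_a/(F_{a-1}J_{22})$ is $1+O(Z^2)$ for a tip and $1$ otherwise. Now apply Proposition \ref{curve}(c),(d). Outside small discs around the points $y_a$, the jumps are exponentially close to $t_l^{\sigma_3}\Pi$ on $\Sigma_l$ and to $I$ elsewhere, with exponential decay at infinity. The lower half-plane is treated identically.

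\subsubsection{Global Parametrix}
We again bend the bands downwards, and put
\[
V_a=\bp1&0\\ \tau_a^-/(y-y_a)&1\ep\bp1&\tau_a^+/(y-y_a)\\0&1\ep .
\]

\begin{RHP}\label{RH2}
Find $\cN$, holomorphic off $\Sigma$ and the nodes, such that
\begin{itemize}
\item $\cN_+=\cN_-t_l^{\sigma_3}\Pi$ on $\Sigma_l$, with at most inverse fourth-root singularities at the ends;
\item $\cN V_a^{-1}$ is holomorphic at each node $y_a$;
\item $\cN=(I+\cN_1/y+\cdots)\,y^{j\sigma_3}$ at infinity.
\end{itemize}
\end{RHP}

\begin{prop}\label{global}
If $|\Theta_j|\ge\delta\|\Theta_j\|$ and $x$ is large, this problem has a solution. It is bounded uniformly in $x$ on compact sets avoiding the ends and the nodes, and
\begin{equation}\label{N1}
(\cN_1)_{12}=i\,b^{2j+1}\Theta_{j+1}/\Theta_j+O(1/x).
\end{equation}
\end{prop}

\begin{proof}
Regard $t_l$ $(l\ge1)$ and $\tau_a^\pm$ as free parameters. Suppose first that $\tau_a^+\tau_a^-=0$ at every node. Let $\Theta(\xi)$ be the series $\Theta_0$ with its term $\mathbf m$ multiplied by $\xi^{\mathbf m}$. Write $E=(E_\alpha)$ and multiply vectors componentwise. Then $\Theta_j=\Theta(E(\infty)^{-2j})$, and shifting $m_l$ by one gives
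\begin{equation}\label{quasi}
\Theta(\xi)=t_lE_l(e_l)\,\xi_l\,\Theta\big(E(e_l)^2\xi\big),\qquad l\geq1 .
\end{equation}
Put
\[
\mathsf n=B^{-j}\,\Theta\big(E\,E(\infty)^{-2j-1}\big),\qquad \mathsf n^*=iB^{j+1}\,\Theta\big(E^{-1}E(\infty)^{-2j-1}\big).
\]
On $\Sigma_l$ let $\omega=BE_l(e_l)/(B(e_l)E_l)$, where $E_0=1$. Then $\omega_+\omega_-=1$. By \eqref{quasi}, or directly for $l=0$, we have $\mathsf n^*_\pm=i\omega_\pm t_l\mathsf n_\mp$.

The function $\omega$ equals $1$ at $e_l$ and has winding number $-1$ around $\Sigma_l$. So a branch of $\ln(i\omega_+)$ runs from $-i\pi/2$ to $i\pi/2$ along $\Sigma_l$. Consequently
\[
\Upsilon(y)=\exp\Big(-\frac1{2\pi i}\int_\Sigma\frac{\ln(i\omega_+(t))}{t-y}\,dt\Big)
\]
has inverse fourth-root singularities at all ends, and $\Upsilon_-=i\omega_+\Upsilon_+$. The row $\mathbf n_j=\Upsilon\cdot(\mathsf n,\mathsf n^*)$ thus has the required jumps.

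Consider a node with $\tau_a^-=0$. There $\mathsf n$ is regular, and only the terms with $m_a=0$ contribute to $\mathsf n(y_a)$. The pole of $\mathsf n^*$ comes from the terms with $m_a=1$. Comparing them term by term with \eqref{recip} gives
\[
\operatorname*{res}_{y_a}\mathsf n^*=\frac{i\,c_a(1)e^{2xU(y_a)}}{E_a'(y_a)}\,\mathsf n(y_a)=\tau_a^+\mathsf n(y_a).
\]
If $\tau_a^+=0$, we get $\operatorname{res}_{y_a}\mathsf n=\tau_a^-\mathsf n^*(y_a)$ in the same way. Hence, for $\Theta_j\ne0$, the matrix with rows $b^j\mathbf n_j/\Theta_j$ and $-ib^{-j}\mathbf n_{j-1}/\Theta_j$ is a solution, and \eqref{N1} holds with no error.

By \eqref{bounds}, the actual parameters lie within $O(x^{-1/2})$ of a compact set of parameters of this kind. A small change of $\tau_a^\pm$ amounts to a jump close to $I$ on a circle around $y_a$. So the problem remains solvable near that set, with holomorphic dependence on the parameters. The difference $(\cN_1)_{12}-ib^{2j+1}\Theta_{j+1}/\Theta_j$ is holomorphic there and vanishes when all $\tau_a^+\tau_a^-$ vanish. Its Taylor series therefore lies in the ideal generated by these products, and the difference is $O(1/x)$.
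\end{proof}

We return to the straight bands by analytic continuation from below.

\subsubsection{Local Parametrices at Tips and Edges}
Here $G_a$ vanishes like $(y-y_a)^{3/2}$, and the zero set of $\Re G_a$ divides a disc into three sectors. Throughout the disc, $\Phi$ is built from three vectors:
\begin{itemize}
\item at a tip, the columns of $\Phi_0T_{a-1}$ and the second column of $\Phi_0T_a$;
\item at a right edge, the first column of $\Phi_0T_{a-1}$ and the columns of $\Phi_0T_a$;
\item at a left edge, the columns of $\Phi_0T_{a-1}$ and the second column of $\Phi_0T_a$.
\end{itemize}
By the conditions on $A$, $C_0$ and $C_r$, they satisfy a linear relation whose coefficients do not vanish in the disc. Let $\frac23\zeta^{3/2}=xG_a$. Replace the three vectors by multiples of $(\mathcal A,\mathcal A')^T$, where $\mathcal A(\zeta)$ runs over the solutions of the Airy equation that decay in the corresponding sectors. Choose the multiples to preserve the linear relation and the Wronskians.

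This is the usual Airy parametrix \cite{DKMVZ}. It has exactly the jumps of $X$. On the boundary of the disc the exponentials cancel against $F^{\sigma_3}$, by the same computation of exponents as above. There it equals $x^{-\sigma_3/6}(I+O(1/x))\mathcal P_\infty$, where $\mathcal P_\infty$ has the jump and the fourth-root singularity of $\cN$, and $\mathcal P_\infty^{\pm1}$ are uniformly bounded on the circle. We multiply on the left by the holomorphic matrix $\cN\mathcal P_\infty^{-1}x^{\sigma_3/6}$. The result equals $(I+O(1/x))\cN$ on the circle. The lower ends of the walls are treated likewise.

\subsubsection{Local Parametrices at Nodes}
Let $J_a=Z^{\sigma_3}C$ and $\nu=\nu_a$. Define a conformal coordinate by $xG_a=-i\zeta^2/4$, with $\zeta'(y_a)=(2x|k'(y_a)|)^{1/2}$. In terms of parabolic cylinder functions, put
\[
\Xi=e^{i\pi\nu/4}\bp D_\nu(e^{-i\pi/4}\zeta)&\beta^+e^{i\pi/4}D_{-\nu-1}(e^{i\pi/4}\zeta)\\ \beta^-e^{-i\pi/4}D_{\nu-1}(e^{-i\pi/4}\zeta)&D_{-\nu}(e^{i\pi/4}\zeta)\ep,
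\]
\[
\beta^\pm=-r_a^\pm\frac{\Gamma(1\pm\nu)}{\sqrt{2\pi}}e^{i\pi(2\nu\mp1)/4}.
\]
Since $r_a^+r_a^-=1-e^{-2\pi i\nu}$, we have $\beta^+\beta^-=i\nu$. The identity
\[
D_\nu(z)=\frac{\Gamma(1+\nu)}{\sqrt{2\pi}}\big(e^{i\pi\nu/2}D_{-\nu-1}(iz)+e^{-i\pi\nu/2}D_{-\nu-1}(-iz)\big)
\]
then shows that the second column of $\Xi C$ is recessive in the second quadrant, and its first column in the third. Hence the expansion
\[
\bp1+O(\zeta^{-2})&\beta^+/\zeta+O(\zeta^{-3})\\ \beta^-/\zeta+O(\zeta^{-3})&1+O(\zeta^{-2})\ep\zeta^{\nu\sigma_3}e^{i\zeta^2\sigma_3/4}
\]
holds for $\Xi$ around $\arg\zeta=0$, for $\Xi C\,C_{22}^{\sigma_3}$ around $\arg\zeta=\pi$, and for $\Xi C\,C_{11}^{-\sigma_3}$ around $\arg\zeta=-\pi$. Each column keeps its expansion in the adjacent lens in which it is used.

The function $\chi=\kappa_{a-1}^{-1}e^{S}\zeta^{-\nu}e^{x(U-\Omega+\Omega(y_a))}$, continued from above, is holomorphic in the disc. It satisfies $|\chi|\asymp x^{-\Re\nu/2}$ and $F_{a-1}/Z=e^{xG_a}\zeta^{-\nu}/\chi$. In the definition of $X$, replace $\varkappa^{\sigma_3}\Phi_0T_{a-1}Z^{\sigma_3}$ by $\chi^{\sigma_3}\Xi$. The resulting matrix $\mathcal P$ has exactly the jumps of $X$. Since $|\Re\nu|\le\frac12$, on the upper half of the circle
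\[
\mathcal P=\bp1&\beta^+\chi^2/\zeta\\ \beta^-\chi^{-2}/\zeta&1\ep+O(1/x).
\]
The same holds for $\mathcal P\,t_l^{\sigma_3}\Pi$ on the lower half. By \eqref{c}, the off-diagonal entries equal $\tau_a^\pm/(y-y_a)+H^\pm$ with holomorphic $H^\pm=O(x^{-1/2\mp\Re\nu})$. So the right side is $HV_a+O(1/x)$, where
\[
H=\bp1&0\\H^-&1\ep\bp1&H^+\\0&1\ep .
\]
We take $(\cN V_a^{-1})H^{-1}\mathcal P$ as the parametrix, with the first factor continued holomorphically from above. It equals $(I+O(1/x))\cN$ on the circle.

\subsection{Asymptotics as $x\to\infty$}

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)}]
Let $\hat X$ be $\cN$ outside the discs and the local parametrix inside each disc. We look for $X=\mathcal R\hat X$. The jumps of $\mathcal R$ are $I+O(1/x)$ on the circles. Elsewhere they are exponentially close to $I$ and decay exponentially at infinity. The small norm theorem \cite[Theorem 8.1]{FIKN} gives a solution $\mathcal R=I+\mathcal R_1/y+\cdots$ with $\mathcal R_1=O(1/x)$. Undoing the transformations yields an entire $\Phi_0$ of order at most $1$, and so the solution of Problem \ref{RH1}. Therefore $\varkappa^2\epsilon^ju_j=(\cN_1)_{12}+O(1/x)$. With \eqref{N1} this is \eqref{infty}.
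\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(iii)}]
\emph{The excluded set.} The argument is a variant of the non-vanishing theorem for tau functions in \cite{SW}. Suppose the assertion fails along intervals $[x_i,x_i+1]$. On each of them use \eqref{reduce} with the integers taken at $x_i$, and pass to a subsequence along which the parameters at $x_i$ converge. The limit series $\Theta$ has $\tau_a^+\tau_a^-=0$ at every node. Put $\mathbf u=(2U(e_\alpha))$. The entire function $t\mapsto\Theta(E(\infty)^{-2j}e^{t\mathbf u})$ vanishes on a set of positive measure, hence identically. So the set
\[
\mathcal Z=\{\xi:\ \Theta(\xi e^{t\mathbf u})=0\text{ for all }t\}
\]
is not empty.

For $\xi\in\mathcal Z$, form the row $\mathbf n_0=(n_1,n_2)$ from the series $\Theta(\xi e^{t\mathbf u}\,\cdot\,)$. Both entries are $O(1/y)$. The jump and residue conditions of $\mathbf n_0e^{tU\sigma_3}$ do not depend on $t$. So the determinant of this row and its $t$-derivative,
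\[
n_1\partial_tn_2-n_2\partial_tn_1-2Un_1n_2,
\]
is entire in $y$. It is $O(1/y)$, hence zero. If $\mathbf n_0\not\equiv0$, both entries are nonzero by the jump condition, and for generic $t$ the last term dominates at infinity. Thus $\mathbf n_0\equiv0$, which means that $\xi E(y)/E(\infty)\in\mathcal Z$ for all $y$ other than the nodes. The differentials $d\ln E_\alpha$ are linearly independent, so products of the vectors $E(y)/E(\infty)$ fill an open set. Hence $\Theta\equiv0$. This is impossible, since its constant term is $1$.

\emph{The limit curve.} Let $\mathcal T(\lambda)$ be the transfer matrix of the recurrence \eqref{lax} over one period. The rescaled spectral curve is $z+\epsilon^N/z=x^{-N}\operatorname{tr}\mathcal T(xy)$. By the shift relations in Lemma \ref{jost}, $x^{-N}\mathcal T$ is conjugate to
\[
\Phi_0(\lambda-N)\operatorname{diag}(1,\epsilon^N)\,\Phi_0(\lambda)^{-1}.
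\]
Inside region $0$ we have $X(y-N/x)=X(y)+O(1/x)$ and $F(y)/F(y-N/x)\to e^{Nk}$. So the trace tends to $P(y)$. The polynomial $P$ determines the set $\{\Re k=0\}$ of Appendix \ref{appA} and the weights of its components, hence the type.

\emph{Every type occurs.} Run the algorithm of Proposition \ref{euclid} backwards with real Euclid and Schur steps. A real translation of $\lambda$ and a choice of $c_*$ make both extreme coefficients of $W$ equal to $1$. By what we have proved, Problem \ref{RH1} with these data has solutions $Y^{(j)}$ for $N$ consecutive $j$ on some interval of large $x$, with asymptotics valid in sectors around the four rays. The shift $\lambda\mapsto\lambda+N$ extends this to all $j$. The Phragm\'en-Lindel\"of argument shows that $Y^{(j+1)}(Y^{(j)})^{-1}$ and $\dot Y^{(j)}(Y^{(j)})^{-1}$, the derivative being taken at fixed $\lambda$, are polynomials of degree one in $\lambda$. Their coefficients give \eqref{lax} with $h_{j+N}=\epsilon^Nx^{2N}h_j$, and so a solution of \eqref{toda}. It is real by uniqueness. The asymptotics in regions $0$ and $M$ identify the columns of $Y$ with $p$ and $q/W$, so its monodromy data are $(f,W)$.
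\end{proof}

\section{Asymptotics near $x=0$}\label{nearzero}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
Choose $c$ and $\delta_0>0$ with $\Re\sigma_{m-1}+2\delta_0<c<\Re\sigma_m-2\delta_0$. Take $j=m$ and put
\[
\mathcal Y=x^{m\sigma_3}Y(x^\lambda\pi_m)^{-\sigma_3}.
\]
By Stirling's formula and the normalization of $\sum\sigma_j$, we have $\pi_m\sim\sqrt{2\pi}/\Gamma(\lambda-m+\frac12)$. So $\mathcal Y\to I$ on the four rays. The zeros of $\pi_m$ are the $\sigma_j$ with $j<m$. Thus the first column of $\mathcal Y$ has poles only to the left of $\Re\lambda=c$, and the second only to the right.

Let $\mathcal L_\pm$ be the positively oriented boundaries of half-strips $\pm(\Re\lambda-c)>\delta_0$, $|\Im\lambda|<C$, which contain these poles. Let $\hat f$ be a trigonometric polynomial inverse to $f$ modulo $W$, and put
\[
v=x^{2\lambda}R\pi_m^2,\qquad \hat v=x^{-2\lambda}\hat fW/\pi_m^2 .
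\]
Define $\hat{\mathcal Y}$ to be $\mathcal Y\left(\begin{smallmatrix}1&-v\\0&1\end{smallmatrix}\right)$ inside $\mathcal L_+$, $\mathcal Y\left(\begin{smallmatrix}1&0\\-\hat v&1\end{smallmatrix}\right)$ inside $\mathcal L_-$, and $\mathcal Y$ elsewhere. By \eqref{entire} it has no poles. The jumps of $x^{-c\sigma_3}\hat{\mathcal Y}x^{c\sigma_3}$ are $I+O(x^{2\delta_0})$ and decay faster than exponentially along $\mathcal L_\pm$. The small norm theorem and uniqueness in Problem \ref{RH1} give
\begin{equation}\label{small}
x^{-c\sigma_3}\hat{\mathcal Y}x^{c\sigma_3}=I+O(x^{2\delta_0}).
\end{equation}
This is uniform in $\lambda$, because the contours can be moved slightly.

Consider $\mathsf m=\mathcal Y_{12}/\mathcal Y_{22}=h_{m-1}q_m/q_{m-1}$. Along the rays, the recurrence gives the asymptotic continued fraction
\[
\mathsf m\sim\cfrac{h_m}{\lambda-\mathsf b_m-\cfrac{\mathsf a_{m+1}}{\lambda-\mathsf b_{m+1}-\cdots}}=\sum_{i\ge0}\frac{\hat\mu_i}{\lambda^{i+1}} .
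\]
By the classical formula for such fractions, $\det(\hat\mu_{i+i'})_{0\le i,i'<l}=h_m\cdots h_{m+l-1}$. This is the left side of \eqref{zero}.

By \eqref{small}, $\mathsf m$ is holomorphic outside $\mathcal L_+$, and $\hat{\mathcal Y}_{12}/\hat{\mathcal Y}_{22}$ is holomorphic inside. Since $\det\hat{\mathcal Y}=1$, Cauchy's formula gives
\[
\hat\mu_i=\frac1{2\pi i}\int_{\mathcal L_+}\lambda^i\,\tilde v\,d\lambda,\qquad \tilde v=\mathsf m-\frac{\hat{\mathcal Y}_{12}}{\hat{\mathcal Y}_{22}}=\frac{v}{\hat{\mathcal Y}_{22}(\hat{\mathcal Y}_{22}+v\hat{\mathcal Y}_{21})},
\]
with the inner values of $\hat{\mathcal Y}$. Away from the poles of $R$ we have $\tilde v=v(1+O(x^{2\delta_0}))$. Deform $\mathcal L_+$ into $\mathcal L_++N$ and disjoint circles of a fixed radius less than $\delta_0/2N$ around $\sigma_m,\dots,\sigma_{m+n}$. By Rouch\'e's theorem, $\tilde v$ has as many poles as $v$ inside each circle.

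Write the Hankel determinant as Heine's $l$-fold integral of the squared Vandermonde determinant. A term vanishes if some circle carries more variables than it encloses poles. In each remaining term with all variables on the circles, replacing $\tilde v$ by $v$ costs at most the error in \eqref{zero}. These terms then add up to $\det(\mu_{i+i'})$. On $\mathcal L_++N$ we have $\Re\lambda>\Re\sigma_{m+n}+3\delta_0$, so the terms with a variable there are also within the error.

For $l=1$, \eqref{zero} determines the poles of $R$ with real part $\Re\sigma_m$ and their principal parts. Varying $m$ gives all of them. If the real parts are distinct, we obtain \eqref{Rexp}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{curve}}\label{appA}

\subsection{The Folded Comb}
Let $0=\theta_0<\dots<\theta_{g+1}=\pi$, where $\theta_{l+1}-\theta_l$ is $\pi/N$ times the weight of the $l$-th wall or band. For $\ell\in[0,\infty)^g$, take the half-strip $\Re k>0$, $0<\Im k<\pi$ and remove the slits $i\theta_l+[0,\ell_l]$, $1\le l\le g$. For each wall, glue the side $i[\theta_l,\theta_{l+1}]$ to itself by reflection in its midpoint.

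The result is conformally a half-plane. Let $y(k)$ map it onto $\Im y>0$ with $y=e^k+O(e^{-k})$. The images of the sides, together with their mirror images, are the cuts $\Sigma_l$. The points $y_a$ are the images of $i\eta_a$. If all $\ell_l>0$, the inverse function $k$ has property (a), by the reflection principle. For any $\ell$, $\Re k$ is the Green function of $\C\setminus\Sigma$, so $\Re k=\int\ln|y-t|\,d\mu(t)$ for a probability measure $\mu$.

Let $\mathcal I_l\subset\R$ be the image of the $l$-th slit, and put
\[
H_l=\int_{\mathcal I_l}\Re k\,dy,\qquad K_l=\frac12\int_{\theta_l}^{\theta_{l+1}}\Im y(i\eta)\,d\eta .
\]
Thus $K_l>0$ for a wall and $K_l=0$ for a band. As we move up the boundary of the comb, $\Re\Omega$ drops by $K_l$ along each half of the $l$-th side and rises by $H_l$ around the $l$-th slit. So $\Re\Omega$ takes one value at all $y_a$ exactly when
\begin{equation}\label{boutroux}
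H_l=K_{l-1}+K_l,\qquad 1\le l\le g .
\end{equation}
Green's formula for $\Re\Omega$ and $\Re k$ gives $\int_0^\pi\Re\Omega(i\eta)\,d\eta=0$. Under \eqref{boutroux} the mean of $\Re\Omega$ on each side is the common value, so that value is $0$. Thus \eqref{boutroux} implies (b).

We solve \eqref{boutroux} in a cube $[0,L]^g$. Both sides are continuous in $\ell$ by Carath\'eodory's convergence theorem, since all our surfaces are obtained from the one with $\ell=0$ by cutting along initial segments of fixed arcs.

If $\ell_l=0$, then $H_l=0<K_{l-1}+K_l$, because two bands are never adjacent.

If $\ell_l=L$, then $\max_{\mathcal I_l}\Re k=L$. Let $\Sigma'$ be $\Sigma_{l-1}$ or $\Sigma_l$. This continuum touches $\mathcal I_l$, its capacity is at least $\frac14\diam\Sigma'$, and its Green function dominates $\Re k$. Hence
\[
L\le\ln\frac{4(|\mathcal I_l|+\diam\Sigma')}{\diam\Sigma'} .
\]
For $L\ge\ln8$ this gives $\diam\Sigma'\le|\mathcal I_l|$, so $K_{l-1}+K_l\le\pi|\mathcal I_l|$. The mean of $\ln|y-t|$ over an interval is at least its maximum there minus an absolute constant $C$. Integrating against $\mu$ gives $H_l\ge(L-C)|\mathcal I_l|$. Thus $H_l>K_{l-1}+K_l$ when $L$ is large.

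The Poincar\'e-Miranda theorem now gives a solution of \eqref{boutroux} in the interior of the cube. We fix one.

\subsection{The Sign Pattern}
We obtain (c) and (d) after an isotopy of the walls that fixes their tips and feet. The functions $k$ and $\Omega$ are continued analytically during the isotopy, so (a) and (b) persist. Put
\[
\phi=-\frac{\Re G}{\Im y},\qquad\text{so that}\qquad \Re G_a=(\eta_a-\phi)\Im y .
\]
Number the walls $i=1,\dots,m$ from right to left. Let wall $i$ come from the side of the comb between heights $\alpha_i<\beta_i$, and put $\beta_0=0$, $\alpha_{m+1}=\pi$. Denote the right and left sides of its upper half by $\mathsf R_i$ and $\mathsf L_i$. We record three facts.

\emph{1. Values on the walls.} At $k=i\eta$ we have $\phi=\eta+\Re\Omega/\Im y$. Apart from the tip, $\Re\Omega$ is positive on $\mathsf R_i$ and negative on $\mathsf L_i$. Therefore
\begin{equation}\label{adm}
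\phi>\alpha_i\ \text{ on }\mathsf R_i,\qquad \phi<\beta_i\ \text{ on }\mathsf L_i .
\end{equation}
The values on opposite sides add up to $\alpha_i+\beta_i$, so the two inequalities are equivalent. Off the walls, the horizontal derivative of $\phi$ is $-\Re k/\Im y\ne0$. On them, away from the tips, the vertical derivative is $(\eta-\phi)/\Im y\neq0$. So $\phi$ has no critical points away from the tips, and this remains true after any isotopy.

\emph{2. Sources.} On each of the $m+1$ intervals into which the feet divide $\R$, the function $\Re G$ increases from negative to positive values. It vanishes either at one point, simply, or on one band. Call this point or band a \emph{source}. We get sources $\mathsf S_0,\dots,\mathsf S_m$, with $\mathsf S_i$ just to the left of wall $i$. At all other real points $|\phi|\to\infty$.

For each real $c$, exactly one curve $\phi=c$ issues from each source, and these curves are ordered from right to left by increasing $c$. For a point this is clear. For a band it follows from $\phi=\Im k$ on the band and from $G_a\sim\mathrm{const}\cdot(y-y_a)^{3/2}$ at its edges. In particular the curve of level $\eta_a$ starts at $y_a$ if $y_a$ is an edge or a node of that band. By \eqref{Ga}, exactly one curve of each level goes to $\infty$, with $\arg y\to\pi/2$. We count $\infty$ as one more source.

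\emph{3. Three sources around a tip.} Suppose a domain contains a tip $y_a$, meets no other wall, and is bounded by real intervals and by level curves on which $\Re G_a\ne0$. Then its boundary contains at least three sources. Indeed, $\Re G_a$ changes sign across the wall, so its zero set is well defined in the domain, and three zero curves leave the tip. No two of them join, by the maximum principle for $|\Re G_a|$. So they end at sources, and these are distinct by fact 2.

\begin{lem}
The walls can be chosen so that, for all $i$ and all $c\in[\beta_i,\alpha_{i+1}]$, the curve $\phi=c$ from $\mathsf S_i$ runs to infinity without meeting a wall.
\end{lem}

\begin{proof}
Consider the isotopic systems of smooth walls that satisfy \eqref{adm} and in which each $\mathsf R_i$ is transversal to the level $\beta_i$. Choose one with the least total number of points at which $\phi=\beta_i$ on $\mathsf R_i$. These are also the points at which $\phi=\alpha_i$ on $\mathsf L_i$.

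Call a curve from the statement bad if it does not reach infinity in $\mathcal D$. By \eqref{adm} it then ends at another real source, on some $\mathsf R_{i'}$ with $i'\le i$, or on some $\mathsf L_{i'}$ with $i'>i$. So it cuts off a bounded part of $\mathcal D$ with at least one tip on its boundary. If there are two such tips, a source lies between them, and the curves from that source are trapped. They are bad and cut off fewer tips.

Hence, if any curve is bad, some bad curve cuts off a single tip, say that of wall $i$. By symmetry we may assume that it starts at $\mathsf S_i$. The curve $\Lambda$ of level $\beta_i$ from $\mathsf S_i$ is then bad as well, and it ends at $\mathsf S_{i-1}$ or on $\mathsf R_i$. The first possibility contradicts fact 3.

So $\Lambda$ ends on $\mathsf R_i$. Continue it through the wall. It emerges from $\mathsf L_i$ with level $\alpha_i$, inside the part cut off by $\Lambda$. By \eqref{adm} it cannot end on $\mathsf R_i$. If it ended at $\mathsf S_i$, we would get a loop through one source enclosing the tip, contrary to fact 3. So it ends on $\mathsf L_i$.

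This level arc and a subarc of $\mathsf L_i$ bound a disc in $\mathcal D$. Push the wall across the disc and slightly beyond. On the new piece of $\mathsf L_i$, $\phi$ is close to $\alpha_i$ but different from it. Thus \eqref{adm} still holds and at least two of the counted points have disappeared. This contradicts minimality.
\end{proof}

Apply fact 3 to the domain between the curves of level $\alpha_i$ from $\mathsf S_{i-1}$ and of level $\beta_i$ from $\mathsf S_i$. The three zero curves from the tip end at $\mathsf S_{i-1}$, $\mathsf S_i$ and $\infty$. Move the wall, within this domain, to lie between the first two. Then $\Re G_a$ has no zero on it except the tip. It is negative on the right side at the foot, so (c) holds.

Now every $y_a$ is joined to infinity in $\mathcal D$ by a curve $\phi=\eta_a$, and these curves are disjoint. As $\phi$ has no critical points, $\Re G_a$ is positive just to the right of this curve and negative just to its left. Take for $\Gamma_a^\pm$ small displacements to the two sides, which leave $y_a$ at a nonzero angle to the curve and follow the levels $\eta_a\mp\delta$ near infinity. This proves (d). \qed

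\section{Comparison with the Case $n=2$}\label{appB}

Let $N=3$, $\epsilon=1$, $w_1=0$ and $w_0=-w_2=\gamma\ln x+\rho+o(1)$, with $-\frac12<\gamma<1$. Put $\tilde\gamma=(1-\gamma)/3$. By \eqref{Rexp},
\[
\varrho_0:\varrho_1:\varrho_2=\mathsf q:2\cos\pi\tilde\gamma:\mathsf q^{-1},\qquad \mathsf q=e^{2\rho}3^{2\gamma}\frac{\Gamma(1-\tilde\gamma)\Gamma(1-2\tilde\gamma)}{\Gamma(\tilde\gamma)\Gamma(2\tilde\gamma)} .
\]
The type is $(1,1,1)$. There is one band, with $y=2\cosh k$, $B=e^{-k}$, $U=2\sinh k$, and nodes $y_2=1$, $y_3=-1$. One finds $E_2'(1)=-\frac13$, $E_3(1)=-\frac12$, and $\nu_2=\nu_3=-i\mathsf X$, where
\[
e^{2\pi \mathsf X}=\frac{\mathsf q+\mathsf q^{-1}+2\cos\pi\tilde\gamma}{8\cos\pi\tilde\gamma\,\sin^2\pi\tilde\gamma}.
\]
Formulae \eqref{infty} and \eqref{c} give
\begin{align*}
w_0&=-3\Re\big(c_2(1)e^{2\sqrt3ix}\big)+O(1/x)\\
&=\Big(\frac{\sqrt3\,\mathsf X}{2x}\Big)^{1/2}\cos\Big(2\sqrt3x+\mathsf X\ln(24\sqrt3x)+\frac{3\pi}4+\alpha-\arg\Gamma(i\mathsf X)\Big)+O(1/x),
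\end{align*}
with $\alpha=\arg(\mathsf qe^{2\pi i\tilde\gamma}+2\cos\pi\tilde\gamma+\mathsf q^{-1}e^{-2\pi i\tilde\gamma})$. These are the connection formulae of \cite[Theorem 1.1]{GIKMO1}.

\end{document}
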